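\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hs}{\dot{H}^{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Scattering for supercritical gKdV]{Global well-posedness and scattering for the defocusing mass-supercritical generalized KdV equation under a critical Sobolev bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing generalized Korteweg--de Vries equation $u_t+u_{xxx}=(|u|^ku)_x$ for every real $k>4$, with large data in the scale-invariant space $\dot H^{\frac12-\frac2k}(\R)$. We prove that a solution which is bounded in this space throughout its lifespan is global and scatters. Neither the mass nor the energy is assumed to be finite.
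\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long time behavior of large real-valued solutions to the defocusing generalized Korteweg--de Vries equation (gKdV)
\begin{equation}\label{gKdV}
\begin{cases}
\partial_tu+\partial_x^3u=\partial_xF(u),\qquad F(u)=|u|^ku,\\
u(0,x)=u_0(x),\qquad x\in\R.
\end{cases}
\end{equation}
The equation is invariant under translations, under the reflection $u(t,x)\mapsto u(-t,-x)$, and under the scaling $u(t,x)\mapsto\lambda^{2/k}u(\lambda^3t,\lambda x)$. The scaling preserves the norm of $\Hs(\R)$, where
\[
s:=\frac12-\frac2k .
\]
Regular, decaying solutions conserve the mass and the energy,
\[
M(u)=\int_\R u^2\,dx,\qquad E(u)=\int_\R\frac12u_x^2+\frac1{k+2}|u|^{k+2}\,dx .
\]
The power $k=4$ is mass-critical. We always assume that $k>4$. Then $0<s<\frac12$, and neither conservation law is at the critical regularity.

For integer $k\geq4$, Kenig, Ponce and Vega \cite{KPV} proved local well-posedness and small data scattering in $\Hs$; see \cite{Str} for real powers. The large data theory begins with the observation of Tao \cite{T2} that the center of energy moves to the left faster than the center of mass. Kwon and Shao \cite{KS} used it to exclude soliton-like solutions with sufficient spatial decay. In the mass-critical case, Killip, Kwon, Shao and Visan \cite{KKSV} reduced scattering in $L^2$ to a rigidity statement, which Dodson \cite{D2} proved by turning Tao's formula into an interaction Morawetz estimate. For even integers $k>4$, Farah, Linares, Pastor and Visciglia \cite{FLPV} proved scattering for all data in $H^1$. Scattering below the ground state has recently been obtained for the focusing equation as well, in $L^2$ for $k=4$ \cite{P3} and in $H^1$ for even $k>4$ \cite{P2}. All of these large data scattering theorems are set in spaces whose norms are controlled by the conservation laws.

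For the nonlinear Schr\"odinger equation (NLS) one can go further. Following the work of Bourgain \cite{B} and of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} on the energy-critical problem, Kenig and Merle \cite{KM1} introduced the concentration compactness and rigidity method. In \cite{KM2} they used it to show that an \emph{a priori} bound in the critical space $\dot H^{1/2}(\R^3)$ implies scattering for the defocusing cubic NLS. Statements of this form are now referred to as the critical norm conjecture; see \cite{KV,Mu,P1} for other dimensions and powers. The low-dimensional case of $\dot H^{1/2}(\R^2)$ is due to Yu \cite{Y}. There the interaction Morawetz estimate involves the mass, which may be infinite. Her remedy is a long time Strichartz estimate, in the spirit of Dodson \cite{D1}, for the frequencies responsible for the divergence.

To our knowledge, the critical norm conjecture for \eqref{gKdV} has been open for every $k>4$. There are two difficulties.
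\begin{enumerate}
\item Tao's formula involves both the mass and the energy. For a solution in $\Hs$ it diverges at low and at high frequencies simultaneously.
\item The nonlinearity contains a derivative, and a frequency-localized free wave decays only like $|t|^{-1/2}$. This is far too slow for the usual double Duhamel proof of additional regularity.
\end{enumerate}

We prove the conjecture in the whole mass-supercritical range. Let $S(t)=e^{-t\partial_x^3}$.

\begin{thm}[Main theorem]\label{thm Main}
Let $k>4$ be real, and let $u:I\times\R\to\R$ be a maximal-lifespan solution to \eqref{gKdV} with $A:=\sup_{t\in I}\norm{u(t)}_{\Hs}<\infty$. Then $I=\R$,
\[
\norm{u}_{L_x^{5k/4}L_t^{5k/2}(\R\times\R)}\leq C(k,A),
\]
and there are $u_\pm\in\Hs$ such that $\norm{u(t)-S(t)u_\pm}_{\Hs}\to0$ as $t\to\pm\infty$.
\end{thm}

As in \cite{KM2,Y}, the bound on the critical norm is a hypothesis. We do not prove that it holds for all data.

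Our plan follows \cite{Y}. If the theorem fails, there is a minimal counterexample, concentrated at each time near a point $x(t)$ and a frequency $N(t)$. We may take it to be of one of two types.

\smallskip
\noindent\emph{Finite-time blow-up solutions.} Here $N(t)$ grows so quickly that the mass is finite and tends to zero at the blow-up time. This contradicts mass conservation.

\smallskip
\noindent\emph{Quasi-soliton solutions.} Here $u$ is global and $N(t)$ is bounded above. The idea we take from \cite{Y} is to use long time Strichartz estimates to reach an interaction Morawetz estimate that is not available at the critical regularity. The estimates themselves differ from those of \cite{D1,Y}. They are localized in velocity, and they rest on the fact that all Airy waves travel to the left.

We first show that $u$ is small in the scattering norm at distance $\gg R$ from $x(t)$, over time intervals of length $R$. We then sum over dyadic $R$, which gives a Strichartz bound for all time in the region $\{x/t\leq-c\}$. To do so, we trace the waves that are faster than $c$ forward to $t=\infty$ and the slower ones back to $t=0$. Neither family leaves the region. Since all high frequencies escape through this region, we deduce that $u$ is bounded in $\dot H^3$. This removes the divergence at high frequencies.

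The mass may still be infinite. However, an interval of length $T$ carries mass $O(T^{2s})$, and $2s<1$. A compactly supported weight therefore yields an interaction Morawetz estimate on $[0,T]$ with error $o(T)$.

\subsection{Outline of the proof}
For an interval $I$, write $Y(I)=L_x^{5k/4}L_t^{5k/2}(I\times\R)$. The auxiliary space $X(I)\subset Y(I)$ is defined in Section \ref{sec Prelim}.

\begin{defn}[Solution and blow-up]
A solution to \eqref{gKdV} on $I$ is a function $u\in C(I;\Hs)$ that lies in $X(I')$ for every compact $I'\subset I$ and satisfies
\[
u(t)=S(t-t_0)u(t_0)+\int_{t_0}^tS(t-t')\partial_xF(u(t'))\,dt'\qquad(t,t_0\in I).
\]
It blows up forward if $\norm{u}_{Y([t_0,\sup I))}=\infty$. Backward blow-up is defined in the same way.
\end{defn}

\begin{thm}[Local well-posedness]\label{thm LWP}
Each $u_0\in\Hs$ gives rise to a unique maximal-lifespan solution $u$, whose lifespan $I$ is open. Moreover:
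\begin{enumerate}
\item If $t_0\in J\subset I$ and $\norm{u}_{Y(J)}\leq L$, then $\norm{u}_{X(J)}\leq C(L)\norm{u(t_0)}_{\Hs}$.
\item If $u$ does not blow up forward, then $\sup I=\infty$ and $S(-t)u(t)$ converges in $\Hs$ as $t\to\infty$. The same holds backward in time.
\item If $\norm{u_0}_{\Hs}$ is small, then $I=\R$ and $\norm{u}_{X(\R)}\lesssim\norm{u_0}_{\Hs}$.
\end{enumerate}
\end{thm}

Let $L(A)$ be the supremum of $\norm{u}_{Y(I)}$ over all compact $I$ and all solutions with $\sup_I\norm{u}_{\Hs}\leq A$. Set $A_c=\sup\{A:L(A)<\infty\}$. By Theorem \ref{thm LWP} we have $A_c>0$, and Theorem \ref{thm Main} is equivalent to $A_c=\infty$.

\begin{defn}[Almost periodicity]\label{defn AP}
A maximal-lifespan solution $u$ is almost periodic if its lifespan is a union of consecutive intervals $I_j$, $j\in\Z$, with $\norm{u}_{Y(I_j)}=1$, and the following holds. There are numbers $N_j\in2^\Z$ and a locally Lipschitz function $x(t)$ such that, with $N(t):=N_j$ on $I_j$,
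\[
|I_j|\sim_uN_j^{-3},\qquad N_{j+1}\sim_uN_j,\qquad|x'(t)|\lesssim_uN(t)^2,
\]
and the functions $N(t)^{-2/k}u(t,x(t)+\cdot/N(t))$ lie in a compact subset of $\Hs\setminus\{0\}$.
\end{defn}

\begin{thm}[Two scenarios for blow-up]\label{thm Two}
If $A_c<\infty$, there is an almost periodic solution of one of the following types.
\begin{enumerate}
\item A finite-time blow-up solution: $\sup I<\infty$, and $N_j\gtrsim2^{\delta j}$ for some $\delta>0$ and all $j\geq0$.
\item A quasi-soliton: $I=\R$ and $\sup_tN(t)<\infty$.
\end{enumerate}
\end{thm}

Theorem \ref{thm Main} follows once both types are excluded. Section \ref{sec Prelim} contains the basic estimates and the proofs of Theorems \ref{thm LWP} and \ref{thm Two}. Section \ref{sec Finite} excludes the first type. Section \ref{sec Outgoing} develops the linear theory in the outgoing regions. It is used in Section \ref{sec LTS} to prove the long time Strichartz estimates. In Section \ref{sec Quasi} we prove the interaction Morawetz estimate and exclude the second type. Only that section uses the defocusing sign.

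\section{Preliminaries}\label{sec Prelim}

\subsection{Littlewood--Paley theory and function spaces}
Fix a smooth even function $0\leq\varphi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $\lambda,\mu$ denote dyadic numbers. We write $g_{\leq\lambda}=P_{\leq\lambda}g=\varphi(D/\lambda)g$, $g_\lambda=P_\lambda g=g_{\leq\lambda}-g_{\leq\lambda/2}$ and $g_{>\lambda}=g-g_{\leq\lambda}$. Further, $g^h(x)=g(x+h)$ and $\delta_hg=g^h-g$. The norm of $g$ over a spacetime set $\Omega$ means the norm of $\one_\Omega g$. Recall that $\Hs\subset L^{k/2}$.

Set
\[
Z=L_x^{10}L_t^{10/3},\qquad Z'=L_x^{10/9}L_t^{10/7},\qquad\sigma=s+\tfrac12=1-\tfrac2k\in(\tfrac12,1).
\]
By the inequalities of H\"older and Minkowski, for disjoint time intervals $I_j$,
\begin{equation}\label{eq Holder}
\norm{|v|^kg}_{Z'}\leq\norm{v}_Y^k\norm{g}_Z,\qquad\sum_j\norm{v}_{Y(I_j)}^{5k/2}\leq\norm{v}_{Y(\cup I_j)}^{5k/2}.
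\end{equation}
The vector-valued Littlewood--Paley theorem gives
\begin{equation}\label{eq LP}
\norm{g}_Z^2\lesssim\sum_\lambda\norm{g_\lambda}_Z^2,\qquad\sum_\lambda\norm{G_\lambda}_{Z'}^2\lesssim\norm{G}_{Z'}^2 .
\end{equation}
The Hilbert transform is bounded on $Z$ and $Z'$. Hence so is any multiplier $m(D)$ of bounded variation, with norm $O(\norm{m}_{BV})$, where $\norm{m}_{BV}=\norm{m}_\infty+\operatorname{Var}m$.

Define $\norm{g}_B^2=\sum_\lambda\lambda^{2\sigma}\norm{g_\lambda}_Z^2$ and $\norm{G}_{B'}^2=\sum_\lambda\lambda^{2\sigma}\norm{G_\lambda}_{Z'}^2$. Since $0<\sigma<1$, these Besov norms have the usual description by differences:
\begin{equation}\label{eq Diff}
\norm{g}_B^2\sim\int_\R\norm{\delta_hg}_Z^2\frac{dh}{|h|^{1+2\sigma}},\qquad
\norm{G}_{B'}^2\sim\int_\R\norm{\delta_hG}_{Z'}^2\frac{dh}{|h|^{1+2\sigma}}.
\end{equation}
Finally, with $\frac1{q(p)}=\frac12-\frac2p$, let
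\[
\norm{g}_{X_\lambda}=\norm{g}_{L_t^\infty L_x^2}+\sup_{5\leq p\leq20}\lambda^{1-\frac5p}\norm{g}_{L_x^pL_t^{q(p)}},\qquad
\norm{u}_X^2=\sum_\lambda\lambda^{2s}\norm{u_\lambda}_{X_\lambda}^2 .
\]
The choice $p=10$ gives $\norm{u}_B\leq\norm{u}_X$. Summing geometric series, we find that for integers $a\geq1$,
\begin{equation}\label{eq Zbounds}
|h|^{-\sigma}\norm{\delta_hu}_Z+\mu^\sigma\norm{u_{>\mu}}_Z+\mu^{\sigma-a}\norm{\partial_x^au_{\leq\mu}}_Z\lesssim\norm{u}_X.
\end{equation}

\begin{lem}[Refined embedding]\label{lem Embed}
Let $b=\sup_\lambda\lambda^{-2/k}\norm{u_\lambda}_{L^\infty_{t,x}}$. On any time interval,
\[
\norm{u}_Y\lesssim b^{1-\frac4k}\norm{u}_X^{\frac4k}\lesssim\norm{u}_X,\qquad\norm{u}_{L^{2k}_{t,x}}\lesssim\norm{u}_X .
\]
\end{lem}
\begin{proof}
Bernstein's inequality gives $b\lesssim\norm{u}_X$. For $a>0$ put $g_a=\sup_\lambda\lambda^a|u_\lambda|$. As in Hedberg's inequality,
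\[
|u|\leq\sum_\lambda\min(\lambda^{2/k}b,\lambda^{-a}g_a)\lesssim b^{1-\theta}g_a^\theta,\qquad\theta=\frac{2/k}{a+2/k}.
\]
For $a=s$ we have $\theta=4/k$ and $\norm{g_a}_{L^5_xL^{10}_t}\leq\norm{u}_X$. For $a=s+\frac16$ we have $\theta=3/k$ and $\norm{g_a}_{L^6_{t,x}}\leq\norm{u}_X$.
\end{proof}

\subsection{Strichartz estimates}
We use the smoothing and maximal function estimates of \cite{KPV},
\[
\norm{\partial_xS(t)f}_{L_x^\infty L_t^2}+\norm{|D|^{-1/4}S(t)f}_{L_x^4L_t^\infty}\lesssim\norm{f}_{L^2},
\]
and the dispersive estimate $\norm{P_\lambda S(t)}_{L^1\to L^\infty}\lesssim(\lambda|t|)^{-1/2}$. We also use the Christ--Kiselev lemma for mixed norms \cite{MR,BP}. It states that if $G\mapsto\int K(t,t')G(t')\,dt'$ is bounded from $L_x^{p_1}L_t^{q_1}$ to $L_x^{p_2}L_t^{q_2}$ and $\max(p_1,q_1)<\min(p_2,q_2)$, then so is its restriction to $t'<t$.

\begin{lem}\label{lem Strichartz}
For any bounded symbol $m$,
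\begin{equation}\label{eq Str}
\begin{gathered}
\norm{S(t)m(D)f_\lambda}_{X_\lambda}\lesssim\norm{m}_\infty\norm{f_\lambda}_{L^2},\\
\Big\|\int_{t_0}^tS(t-t')m(D)G_\lambda\,dt'\Big\|_{X_\lambda}\lesssim\lambda^{-\frac12}\norm{m}_\infty\norm{G_\lambda}_{Z'}.
\end{gathered}
\end{equation}
In particular, if $u_t+u_{xxx}=G_x$, then $\norm{u}_X\lesssim\norm{u(t_0)}_{\Hs}+\norm{G}_{B'}$.
\end{lem}
\begin{proof}
The first bound follows from the two estimates of \cite{KPV} by H\"older's inequality. Composing it with the dual of its case $p=10$ and applying the Christ--Kiselev lemma gives the second. (The $L_t^\infty L_x^2$ part needs only the dual estimate.)
\end{proof}

\subsection{Local theory and stability}
Write $F(u)-F(v)=V\cdot(u-v)$, where $V=\int_0^1F'(v+\theta(u-v))\,d\theta$. Then $|V|\lesssim(|u|+|v|)^k$ and
\[
|\delta_hV|\lesssim(|u|+|v|+|u^h|+|v^h|)^{k-1}(|\delta_hu|+|\delta_hv|).
\]
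Since $\delta_h(Vg)=V^h\delta_hg+g\,\delta_hV$, we obtain from \eqref{eq Holder} and \eqref{eq Diff} that
\begin{align}
\norm{F(u)}_{B'}&\lesssim\norm{u}_Y^k\norm{u}_X,\label{eq NL1}\\
\norm{Vg}_{B'}&\lesssim(\norm{u}_Y+\norm{v}_Y)^{k-1}(\norm{u}_X+\norm{v}_X)(\norm{g}_B+\norm{g}_Y).\label{eq NL2}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm LWP}]
Suppose that $\norm{u_0}_{\Hs}\leq A$ and $\norm{S(t)u_0}_{Y(J)}\leq\eta$, with $\eta^{k-1}A$ small. By Lemma \ref{lem Strichartz}, \eqref{eq NL1} and \eqref{eq NL2}, the Duhamel map is a contraction in $X(J)$ on the set $\{\norm{u}_X\leq CA,\ \norm{u}_Y\leq2\eta\}$. This gives existence and (3). Uniqueness follows from \eqref{eq NL2} on short intervals.

For (1), use \eqref{eq Holder} to divide $J$ into $O_L(1)$ intervals on which the $Y$ norm is small, and apply \eqref{eq NL1} on each. In (2), part (1) and \eqref{eq NL1} show that $S(-t)u(t)$ is Cauchy as $t\to\sup I$. If $\sup I$ were finite, $u$ could therefore be extended.
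\end{proof}

\begin{thm}[Stability]\label{thm Stability}
Let $\tilde u\in C(J;\Hs)$ solve $\tilde u_t+\tilde u_{xxx}=\partial_x(F(\tilde u)+G)$ with $\norm{\tilde u}_{X(J)}\leq L$, and let $t_0\in J$. Suppose that $\norm{u_0-\tilde u(t_0)}_{\Hs}+\norm{G}_{B'(J)}\leq\eps\leq\eps_0(L)$. Then the solution with $u(t_0)=u_0$ exists on $J$, and $\norm{u-\tilde u}_{X(J)}\leq C(L)\eps$.
\end{thm}
\begin{proof}
Divide $J$ into $O_L(1)$ intervals on which $\norm{\tilde u}_Y\leq\eta(L)$. Let $t_1$ be the starting time of one of them, and let $w=u-\tilde u$. On that interval \eqref{eq NL2} gives
\[
\norm{w}_X\lesssim\norm{w(t_1)}_{\Hs}+\eps+(\eta+\norm{w}_X)^{k-1}(L+\norm{w}_X)\norm{w}_X .
\]
By continuity $\norm{w}_X\lesssim\norm{w(t_1)}_{\Hs}+\eps$, and we iterate.
\end{proof}

\subsection{Minimal blow-up solutions}
We adapt the minimization argument of \cite{KM2,KV}. As in \cite{B}, we remove a single bubble, so no full profile decomposition is needed.

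\begin{lem}[Decoupling]\label{lem Decouple}
Let $J=[0,b]$ or $[0,\infty)$, and let $U\in X(J)$. Let $W_n$ be solutions on $J_n=[0,b_n]\subset J$, bounded in $X(J_n)$, with $W_n(0)\rightharpoonup0$ in $\Hs$. Then
\begin{enumerate}
\item $\sup_{t\in J_n}|\langle S(-t)W_n(t),\psi\rangle_{\Hs}|\to0$ for every $\psi\in\Hs$;
\item $\norm{F(U+W_n)-F(U)-F(W_n)}_{B'(J_n)}\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Extend $W_n$ to $t>b_n$ as a free wave. It is then bounded in $X([0,\infty))$, and its forcing $G_n=\one_{J_n}F(W_n)$ is bounded in $B'$ and in $L_{t,x}^{2k/(k+1)}$. By the Aubin--Lions lemma, every subsequence has a further subsequence along which $W_n\to W$ in $L^2_{\rm loc}$ and almost everywhere, and $b_n\to b_\infty\in[0,\infty]$. Then $W\in X$ and $G_n\rightharpoonup\one_{[0,b_\infty)}F(W)$. For $\hat\psi\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{eq Weak}
\langle W_n(t),S(t)\psi\rangle=\langle W_n(0),\psi\rangle-\int_0^t\langle G_n,\partial_xS(t')\psi\rangle\,dt' .
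\end{equation}
In the limit, $W$ satisfies the Duhamel formula with zero data and forcing $\one_{[0,b_\infty)}F(W)$. By \eqref{eq NL1} on successive short intervals, $W=0$. So $W_n\to0$ in $L^2_{\rm loc}$ along the whole sequence, and $|G_n|\rightharpoonup0$ in $L^{2k/(k+1)}_{t,x}$.

For fixed $T$, the part $t'\leq T$ of the integral in \eqref{eq Weak} thus tends to zero uniformly in $t$. The rest is $O_\psi(\norm{\partial_xS(t')\psi}_{Z([T,\infty))})$, which is small for large $T$. By density this proves (1).

For (2), let $H(a,b)=F(a+b)-F(a)-F(b)$. Then $|\partial_aH|\lesssim|b|(|a|+|b|)^{k-1}$, and symmetrically for $\partial_bH$. Let $\mathcal L=L_x^{r}L_t^{q}$, where $\frac1r=\frac1{10}+\frac4{5k}$ and $\frac1q=\frac3{10}+\frac2{5k}$, so that $Y\cdot Z\subset\mathcal L$. H\"older's inequality gives
\[
\norm{\delta_hH(U,W_n)}_{Z'}\lesssim\norm{(|W_n|+|W_n^h|)\,\delta_hU}_{\mathcal L}+\norm{(|U|+|U^h|)\,\delta_hW_n}_{\mathcal L}.
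\]
We must show that both terms tend to zero in $L^2(|h|^{-1-2\sigma}dh)$. Interpolation with the bound in $Y$ shows that $W_n\to0$ in $\mathcal L_{\rm loc}$.

The first term is $O(\norm{\delta_hU}_Z)$. It tends to zero for each $h$, as we see by approximating $\delta_hU$ in $Z$ by bounded functions of compact support. Dominated convergence applies.

In the second term we may assume that $U$ is bounded with compact support, by approximation in $Y$ and \eqref{eq Diff}. The term is then bounded, and tends to zero for each $h$. Moreover $q=q(p)$ with $\frac1p=\frac1{10}-\frac1{5k}$, and $1-\frac5p=\frac12+\frac1k$. Hence the term is at most a constant times
\[
\norm{\delta_hW_n}_{L_x^pL_t^q}\lesssim\sum_\lambda\min(1,\lambda|h|)\lambda^{-\sigma-\frac1k}\lesssim|h|^{\sigma+\frac1k}.
\]
Dominated convergence applies again.
\end{proof}

Assume for the rest of this section that $A_c<\infty$. We call a maximal-lifespan solution \emph{critical} if it blows up in both directions and its $\Hs$ norm never exceeds $A_c$.

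\begin{prop}[Compactness]\label{prop PS}
Let $u_n$ be solutions on compact intervals $I^n\ni0$ such that
\[
\limsup_n\sup_{I^n}\norm{u_n}_{\Hs}\leq A_c,\qquad\norm{u_n}_{Y(I^n\cap\{\pm t\geq0\})}\to\infty,\qquad u_n(0)\rightharpoonup f\neq0 .
\]
Then $u_n(0)\to f$ in $\Hs$, and the solution $U$ with $U(0)=f$ is critical.
\end{prop}
\begin{proof}
By the small data theory, $\delta:=\inf_t\norm{U(t)}_{\Hs}>0$. Put $A_1^2=A_c^2-\delta^2/2$, and let $W_n$ be the solution with data $u_n(0)-f$. Let $J=[0,b]$ or $[0,\infty)$ be any interval on which $U$ has finite $Y$ norm. Let $J_n=[0,b_n]$ be the largest subinterval of $J\cap I^n$ on which $\norm{W_n}_Y\leq L(A_1)+1$.

By Lemma \ref{lem Decouple}(2) and stability, $\norm{u_n-U-W_n}_{X(J_n)}\to0$. The set $\{S(-t)U(t):t\in J\}$ is precompact, so Lemma \ref{lem Decouple}(1) gives
\begin{equation}\label{eq Pyth}
\norm{u_n(t)}_{\Hs}^2=\norm{U(t)}_{\Hs}^2+\norm{W_n(t)}_{\Hs}^2+o(1)
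\end{equation}
uniformly on $J_n$. For large $n$ it follows that $\sup_{J_n}\norm{W_n}_{\Hs}\leq A_1$, and hence $\norm{W_n}_{Y(J_n)}\leq L(A_1)$. Therefore $J_n=J\cap I^n$, and $u_n$ is bounded in $Y(J\cap I^n)$.

The choice $J=[0,\infty)$ is thus impossible, so $U$ blows up forward. For compact $J$ we get $J\subset I^n$ for large $n$, and \eqref{eq Pyth} gives $\norm{U(t)}_{\Hs}\leq A_c$. The same holds for negative times by reflection. So $U$ is critical.

By the definition of $A_c$, for each $\eps>0$ there is $t\geq0$ with $\norm{U(t)}_{\Hs}^2>A_c^2-\eps^2$. Then $\limsup_n\norm{W_n(t)}_{\Hs}\leq\eps$ by \eqref{eq Pyth}. The small data theory gives $\limsup_n\norm{W_n(0)}_{\Hs}\lesssim\eps$, so $W_n(0)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Two}]
\emph{Step 1: critical solutions exist.} By Lemma \ref{lem Embed} there is $\eta_0>0$ with the following property. If $\norm{u}_{Y(J)}=1$ and $\sup_J\norm{u}_{\Hs}\leq A_c+1$, then
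\begin{equation}\label{eq Bubble}
\lambda^{-2/k}|u_\lambda(t,x)|\geq\eta_0\quad\text{for some }(t,x,\lambda)\text{ with }t\in J .
\end{equation}
To \emph{normalize} $u$ at such a triple means to move the triple to $(0,0,1)$ by translation and scaling. Let $\cK$ be the set of data $f$ of critical solutions such that $|P_1f(0)|\geq\eta_0$. It is compact by Proposition \ref{prop PS}.

Take solutions with $\Hs$ norm at most $A_c+\frac1n$ whose $Y$ norms tend to infinity. Choose subintervals $J$ of $Y$ norm one such that the norms on both sides of $J$ tend to infinity, and normalize. Proposition \ref{prop PS} then shows that $\cK\neq\emptyset$.

\emph{Step 2: critical solutions are almost periodic.} Let $U_f$ denote the solution with data $f$. Consider the pairs $(t,U_f(t))$ such that $f\in\cK$ and the $Y$ norm of $U_f$ between $0$ and $t$ is at most $2$. We claim that they lie in a compact subset of $\R\times(\Hs\setminus\{0\})$. Indeed, let $f_n\to f$ in $\cK$, and choose $t^-<0<t^+$ so that the norm of $U_f$ exceeds $2$ on both $[t^-,0]$ and $[0,t^+]$. By stability $U_{f_n}\to U_f$ in $X([t^-,t^+])$. So the admissible times for $f_n$ eventually lie in $[t^-,t^+]$, and the claim follows.

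Given a critical solution $u$, divide its lifespan into intervals $I_j$ of $Y$ norm one. In each choose $(t_j,x_j,N_j)$ as in \eqref{eq Bubble}. By the claim, $|I_j|\lesssim N_j^{-3}$, and the functions $N_j^{-2/k}u(t,x_j+\cdot/N_j)$, for $t\in I_j\cup I_{j+1}$, lie in a fixed compact set $\cK'\not\ni0$. The local theory is uniform on $\cK'$, so $|I_j|\gtrsim N_j^{-3}$.

For $g\in\cK'$, the inequality $\lambda^{-2/k}|g_\lambda(x)|\geq\eta_0$ forces $\lambda\sim1$ and $|x|\lesssim1$. At time $t_{j+1}$ this gives $N_{j+1}\sim N_j$ and $|x_{j+1}-x_j|\lesssim N_j^{-1}$. Let $x(t)$ be the piecewise linear function that equals $x_j$ at the left endpoint of $I_j$. Then Definition \ref{defn AP} is satisfied.

\emph{Step 3: the two scenarios.} The selection is a variant of that in \cite{KTV}. Suppose first that there is $\ell$ such that every $j$ is within distance $\ell$ of some $i$ with $N_i\geq2N_j$. Iterating from $j_0=0$, we get indices with $|j_{m+1}-j_m|\leq\ell$ and $N_{j_{m+1}}\geq2N_{j_m}$. They are distinct, so after a reflection $j_m\to+\infty$. Each $i\geq0$ is within $\ell$ of some $j_m$, and then $m\geq i/\ell-1$. Thus $N_i\gtrsim2^{i/\ell}$ and $\sum_{i\geq0}|I_i|<\infty$. This is the first scenario.

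Otherwise, for each $\ell$ there is $j(\ell)$ such that $N_i\leq N_{j(\ell)}$ whenever $|i-j(\ell)|\leq\ell$. Normalize $u$ at the $j(\ell)$-th triple and pass to a subsequential limit $f\in\cK$ of the data. By stability and \eqref{eq Holder}, a compact subinterval of the lifespan of $U_f$ meets a number of the normalized intervals $I_i$ that is bounded as $\ell\to\infty$. Hence, for every $t$ and $\mu$,
\[
\norm{\one_{|D|>\mu}U_f(t)}_{\Hs}\leq\sup_{g\in\cK'}\norm{\one_{|D|>\mu}g}_{\Hs}.
\]
The right side tends to zero as $\mu\to\infty$. So the frequencies selected by \eqref{eq Bubble} for $U_f$ are bounded above. Its intervals then have length $\gtrsim1$, and $U_f$ is a quasi-soliton.
\end{proof}

We will use the following standard consequence of compactness; compare \cite{KTV,KV}.

\begin{lem}[Reduced Duhamel formula]\label{lem Duhamel}
In both scenarios,
\[
u(t)=-\lim_{T\to\sup I}\int_t^TS(t-t')\partial_xF(u(t'))\,dt'\quad\text{weakly in }\Hs .
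\]
\end{lem}
\begin{proof}
We need $\langle u(T),S(T)\psi\rangle_{\Hs}\to0$. By compactness and density, we may assume that $\hat\psi\in C_c^\infty(\R\setminus\{0\})$, and replace the rescaled profile of $u(T)$ by one of finitely many functions of the same kind. The pairing then vanishes unless $N(T)\sim1$. In the first scenario $N(T)\to\infty$. In the second, the pairing is $O(T^{-1/2})$ by the dispersive estimate.
\end{proof}

\section{Impossibility of finite-time blow-up solutions}\label{sec Finite}

\begin{thm}\label{thm Finite}
There is no finite-time blow-up solution in the sense of Theorem \ref{thm Two}.
\end{thm}
\begin{proof}
Suppose that $u$ is one, and let $T_+=\sup I$. After rescaling by $N_j$, the interval $I_j$ has length $O(1)$, and $u$ is bounded there in $L^{k/2}_{t,x}\cap L^{2k}_{t,x}$. Interpolating and scaling back, we get
\[
\int_{I_j}\int_\R|u|^{k+1}\,dx\,dt\lesssim N_j^{-2+\frac2k}.
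\]
This is summable over $j\geq0$, so $F(u)\in L^1([t,T_+)\times\R)$. Lemma \ref{lem Duhamel} and Bernstein's inequality give
\[
\norm{u(t)}_{L^2}\leq\norm{u_{\leq\mu}(t)}_{L^2}+\norm{u_{>\mu}(t)}_{L^2}\lesssim\mu^{\frac32}\norm{F(u)}_{L^1([t,T_+)\times\R)}+\mu^{-s}
\]
for every $\mu$. Hence $M(u(t))$ is finite, and it tends to zero as $t\to T_+$.

It remains to justify mass conservation at this regularity. Let $v=P_{\leq\mu}^2u$. Since $\int v_xF(v)\,dx=0$,
\[
\frac d{dt}\norm{u_{\leq\mu}}_{L^2}^2=-2\int v_x\big(F(u)-F(v)\big)\,dx .
\]
By \eqref{eq Holder} and \eqref{eq Zbounds}, the integral of the right side over a compact time interval is bounded by $C\norm{v_x}_Z\norm{u}_Y^k\norm{u-v}_Z\lesssim\mu^{1-2\sigma}$. This tends to zero as $\mu\to\infty$. So the mass is constant and $u\equiv0$, a contradiction.
\end{proof}

\section{Outgoing regions and the $\cZ$-norm}\label{sec Outgoing}
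This section concerns only the linear equation.

\subsection{Definitions and basic properties}
Fix $0<\tau\leq1$ and let $\tau_n=2^{|n|-1}\tau$. Put $Q_0=[-\tau,\tau]$ and $Q_{\pm n}=\pm[\tau_n,2\tau_n]$ for $n\geq1$.

\begin{defn}[Outgoing regions]
For $c\geq1$ let
\[
\Omega_0(c)=Q_0\times\R,\qquad\Omega_n(c)=\{(t,x):t\in Q_n,\ x/t\leq-c\}\quad(n\neq0),
\]
and define
\[
\norm{g}_{\cZ(c)}^2=\sum_{n\in\Z}\norm{g}_{Z(\Omega_n(c))}^2,\qquad\norm{G}_{\cZ'(c)}^2=\sum_{n\in\Z}\norm{G}_{Z'(\Omega_n(c))}^2 .
\]
\end{defn}

These norms decrease as $c$ grows, and they are invariant under reflection. Let $\psi$ be a Schwartz function, $\lambda\geq1$ and $c'\geq2c$. A translation in $x$ by at most $c'\tau_n/2$ maps $\Omega_n(c')$ into $\Omega_n(c)$. Minkowski's inequality therefore gives
\begin{equation}\label{eq Conv}
\norm{\lambda\psi(\lambda\,\cdot)*g}_{Z(\Omega_n(c'))}\lesssim_\psi\norm{g}_{Z(\Omega_n(c))}+(c'\tau_n)^{-10}\norm{g}_{Z(Q_n)},
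\end{equation}
and the same bound with $Y$ in place of $Z$.

\begin{lem}[Almost orthogonality in time]\label{lem Orth}
Let $\mathcal TG=\int S(t-t')\partial_xm(D)G(t')\,dt'$, where the integral is over $\{t'<t\}$, over $\{t'>t\}$, or over $\R$. For $n,l\geq0$,
\begin{equation}\label{eq Off}
\norm{\mathcal T(\one_{Q_l}G)}_{Z(Q_n)}\lesssim2^{-\frac{|n-l|}{14}}\norm{m}_{BV}\norm{G}_{Z'(Q_l)}.
\end{equation}
Moreover,
\begin{equation}\label{eq Free}
\begin{gathered}
\sum_{n\geq0}\norm{S(t)f}_{Z(Q_n)}^2\lesssim\norm{f}_{\dot H^{-1/2}}^2,\\
\Big\|\int_0^\infty S(-t)\partial_xG\,dt\Big\|_{\dot H^{-1/2}}^2\lesssim\sum_{n\geq0}\norm{G}_{Z'(Q_n)}^2 .
\end{gathered}
\end{equation}
The constants do not depend on $\tau$.
\end{lem}
\begin{proof}
We may take $m=1$ and, by \eqref{eq LP}, work at a single frequency $\lambda$. If $|n-l|\leq1$, use \eqref{eq Str}. Otherwise $|t-t'|\sim\max(\tau_n,\tau_l)$, and it suffices to bound the operator $\mathcal A:G\mapsto\one_{Q_n}\int_{Q_l}S(t-t')P_\lambda G\,dt'$. The dispersive estimate from $L_x^{6/5}$ to $L_x^6$ and H\"older's inequality in time give
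\[
\norm{\mathcal A}_{L^{6/5}_{t,x}\to L^6_{t,x}}\lesssim(\lambda\max(\tau_n,\tau_l))^{-\frac13}(\tau_n\tau_l)^{\frac16}=\lambda^{-\frac13}2^{-\frac{|n-l|}6}.
\]
By the first estimate in \eqref{eq Str} and its dual, $\mathcal A$ maps $(L_x^{20}L_t^{5/2})'$ to $L_x^{20}L_t^{5/2}$ with norm $O(\lambda^{-3/2})$. Interpolation with weights $\frac37$ and $\frac47$ gives $\norm{\mathcal A}_{Z'\to Z}\lesssim\lambda^{-1}2^{-|n-l|/14}$. This proves \eqref{eq Off}. The estimates \eqref{eq Free} follow by Schur's test and the $TT^*$ argument.
\end{proof}

\subsection{Sources outside the outgoing region}
Up to a constant, the kernel of $S(t-t')b(D)$ is the oscillatory integral
\[
K_b=\int e^{i\phi(\xi)}b(\xi)\,d\xi,\qquad\phi(\xi)=(x-y)\xi+(t-t')\xi^3 .
\]
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

\begin{lem}\label{lem Kernel}
Let $1\leq c<c'$ and $t,t'\geq0$. Let $x\leq-c't$ and $y\geq-ct'$, and suppose that $\Theta:=|x|+|y|+t+t'>0$.
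\begin{enumerate}
\item Suppose that $c'=\mu$, $c=\mu/2$ and $t\leq t'$. If $b$ is supported in $\{|\xi|\geq\mu\}$ and $|b^{(j)}(\xi)|\lesssim_j|\xi|^{1-j}$, then $|K_b|\lesssim\mu^{-8}\Theta^{-10}$.
\item Suppose that $c_0\leq c<c'\leq c_0+1$. Let $\kappa=(c'-c)/3$ and $m(\xi)=\chi((3\xi^2-c)/\kappa)$. If $t\leq t'$ and $b=\xi m$, or if $t'\leq t$ and $b=\xi(1-m)$, then $|K_b|\lesssim_{c_0}\kappa^{-20}\Theta^{-10}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $d=(-c't-x)+(y+ct')\geq0$. Then $|x|+|y|\leq d+c't+ct'$, and
\begin{align*}
-\phi'(\xi)&=d+(c'-c)t+(3\xi^2-c)(t'-t)\\
&=d+(c'-c)t'+(c'-3\xi^2)(t-t').
\end{align*}
In case (1), $3\xi^2-c\geq2\xi^2$ on the support of $b$. The first expression gives $|\phi'|\geq d+\mu t'/2\gtrsim\Theta$ and $|\phi^{(j+1)}|\lesssim|\xi|^{-j}|\phi'|$. Each integration by parts gains a factor $(|\xi|\Theta)^{-1}$, and ten of them give the claim.

In case (2), we have $3\xi^2-c\geq\kappa$ on the support of $m$, and $c'-3\xi^2\geq\kappa$ on that of $1-m$. Use the first expression if $t\leq t'$, and the second if $t'\leq t$. Either way,
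\[
|\phi'|\geq d+\kappa\max(t,t')\gtrsim_{c_0}\kappa\Theta,\qquad|\phi^{(j+1)}|\lesssim_{c_0}\kappa^{-1}\langle\xi\rangle^{-j}|\phi'|\quad(j\geq1).
\]
Also $|b^{(j)}|\lesssim_{c_0}\kappa^{-j}\langle\xi\rangle^{1-j}$. Each of ten integrations by parts now contributes a factor $\kappa^{-2}(\langle\xi\rangle\Theta)^{-1}$.
\end{proof}

Given $c$ and a function $G$ on $\{t\geq0\}$, write $G=G^{\rm in}+G^{\rm out}$, where $G^{\rm out}$ is the restriction of $G$ to $\{t>\tau,\ x>-ct\}$. Suppose that $\norm{G}_{Z'(Q_n)}\leq C_1(1+\tau_n)$ for all $n\geq1$. On the support of $G^{\rm out}$ we have $\Theta^{2}\geq(|x|+t+\tau)(|y|+t')$. H\"older's inequality on each $Q_n$ then gives
\begin{equation}\label{eq Tail}
\iint\Theta^{-10}|G^{\rm out}(t',y)|\,dy\,dt'\lesssim_\tau C_1(|x|+t+\tau)^{-5}.
\end{equation}
The $Z(Q_n)$ norms of the right side are summable, and at $t=0$ it belongs to $L_x^2$.

\section{Long time Strichartz estimates}\label{sec LTS}
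Throughout this section $u$ is a quasi-soliton. Its reflection is one as well. By compactness and the local theory,
\begin{equation}\label{eq Short}
\lim_{\delta\to0}\ \sup_t\norm{u}_{Y([t-\delta N(t)^{-3},\,t+\delta N(t)^{-3}])}=0 .
\end{equation}
Since $N(t)$ is bounded, $x(t)$ is globally Lipschitz, and
\begin{equation}\label{eq Crude}
\norm{u}_{X(J)}\lesssim_u1+|J|\quad\text{for every bounded interval }J .
\end{equation}

\subsection{Estimate on exterior rectangles}

\begin{prop}\label{prop Exterior}
There is $C_0=C_0(u)$ such that the sets
\[
\mathcal E(t_*,R)=\{|t-t_*|\leq R,\ |x-x(t_*)|\geq C_0R\}
\]
satisfy, as $R\to\infty$ and uniformly in $t_*$,
\[
\norm{u}_{Y(\mathcal E(t_*,R))}\to0,\qquad\sup_{|h|\leq1}\norm{\delta_hu}_{Z(\mathcal E(t_*,R))}=O_u(1).
\]
\end{prop}
\begin{proof}
By reflection it suffices to treat the right half of $\mathcal E(t_*,R)$. Let $t_1=t_*-R$. If $N(t_1)\leq R^{-1/2}$, then $2RN(t_1)^3\leq2R^{-1/2}$. In that case both claims hold on the whole strip $|t-t_*|\leq R$, by \eqref{eq Short}, Theorem \ref{thm LWP}(1) and \eqref{eq Zbounds}. So assume that $N(t_1)>R^{-1/2}$, and translate so that $t_1=0$ and $x(t_1)=-R$.

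\emph{Step 1: a small comparison solution.} Since $0<s<\frac12$, indicators of half-lines are bounded multipliers on $\Hs$. Also $\one_{x>r}g\to0$ in $\Hs$ as $r\to\infty$, uniformly for $g$ in a compact set. As $RN(0)>R^{1/2}$, the function $\one_{x>0}u(0)$ is $o(1)$ in $\Hs$. The solution $v$ with these data is therefore global, and $\norm{v}_{X(\R)}=o(1)$.

The difference $w=u-v$ satisfies $w_t+w_{xxx}=(Vw)_x$, with $V$ as in \eqref{eq NL2} and $w(0)=\one_{x<0}u(0)$. Following Kato \cite{K}, we introduce an exponential weight. Formally, $z=e^{x-2t}w$ solves
\begin{equation}\label{eq z}
z_t+z_{xxx}+a(D)z=(\partial_x-1)(Vz),\qquad a(\xi)=3\xi^2+3i\xi+1 .
\end{equation}
On the support of $w(0)$ the weight agrees with a Schwartz function. Hence $\norm{z(0)}_{H^s}\lesssim\norm{w(0)}_{\Hs}\lesssim_u1$.

\emph{Step 2: linear estimates with the weight.} Let
\[
\norm{z}_{\tilde X}^2=\norm{z_{\leq1}}_{X_1}^2+\sum_{\lambda>1}\lambda^{2s}\norm{z_\lambda}_{X_\lambda}^2 .
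\]
This norm controls those of $L_t^\infty H^s$, $Z$, $B$ and, as in Lemma \ref{lem Embed}, $Y$. We claim that if $z_t+z_{xxx}+a(D)z=(\partial_x-1)G$ on $J=[t_0,t_0+\ell]$, with $\ell\leq1$, then
\begin{equation}\label{eq Damped}
\norm{z}_{\tilde X(J)}\lesssim\norm{z(t_0)}_{H^s}+\norm{G}_{Z'(J)}+\norm{G}_{B'(J)}.
\end{equation}
Indeed, $\operatorname{Re}a\sim|a|\sim\langle\xi\rangle^2$. For $t\geq0$ and $\lambda>1$ we have
\[
e^{-ta(\xi)}=\int_\R e^{it\omega}m_\omega(\xi)\,d\omega,\qquad m_\omega=\frac{a}{\pi(a^2+\omega^2)},\qquad\sup_{|\xi|\sim\lambda}|m_\omega|\lesssim\frac{\lambda^2}{\lambda^4+\omega^2}.
\]
The last bound has integral $O(1)$ in $\omega$, and multiplication by $e^{it\omega}$ preserves all our norms. So \eqref{eq Str} handles the frequencies $\lambda>1$. For $0\leq t\leq1$, the kernel of $P_{\leq1}S(t)e^{-ta(D)}$ and its derivative in $x$ are $O(\langle x\rangle^{-2})$. Young's inequality then bounds $z_{\leq1}$ in $L_x^pL_t^\infty$ for all $p\geq2$. This proves \eqref{eq Damped}.

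\emph{Step 3: iteration.} By \eqref{eq Short}, \eqref{eq Holder} and \eqref{eq NL2}, there is $\ell=\ell(u)\leq1$ with the following property for all large $R$. On every interval of length at most $\ell$, the Duhamel map of the linear equation for $w$ is a contraction in $X$, and that of \eqref{eq z} is a contraction in $\tilde X$.

For $\psi\in C_c^\infty$ and $t\geq0$, a contour shift gives $S(-t)(e^x\psi)=e^xe^{t(\partial_x+1)^3}\psi$. Testing against such $\psi$ shows that the Picard iterates of the two equations differ exactly by the factor $e^{x-2t}$. This justifies \eqref{eq z}, and gives $\norm{z}_{\tilde X([t_0,t_0+\ell])}\lesssim\norm{z(t_0)}_{H^s}$. After $O_u(R)$ steps,
\[
\norm{e^xw}_{Y([0,2R])}+\norm{e^xw}_{Z([0,2R])}\leq e^{C_2R},\qquad C_2=C_2(u).
\]
So the $Y$ and $Z$ norms of $w$ on $\{0\leq t\leq2R,\ x\geq(C_2+1)R\}$ are at most $e^{-R}$. Since $x(t)$ is Lipschitz, for large $C_0$ this set contains the right half of $\mathcal E(t_*,R)$ and its translates by $|h|\leq1$. Both claims follow from $u=v+w$.
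\end{proof}

\subsection{Global estimate in the outgoing region}
Fix $t_*\in\R$, and translate so that $t_*=0$ and $x(t_*)=0$. In the rest of this section, $C$ denotes constants depending only on $k$. We choose three parameters, in order. First, $\eps>0$ is small in terms of these constants. Second, $\tau\leq1$ is so small that $\norm{u}_{Y(Q_0)}\leq\eps$. Third, $c_0$ is large. Constants $C_*$ may depend on $u,\eps,\tau,c_0$. None of these quantities depends on $t_*$.

If $c_0\geq4C_0$ and $n\neq0$, then $\Omega_n(c_0/2)\subset\mathcal E(0,R)$ with $R=c_0\tau_n/(2C_0)$. By Proposition \ref{prop Exterior} we can take $c_0\geq2/\tau$ so large that
\begin{equation}\label{eq Small}
\norm{u}_{Y(\Omega_n(c_0/2))}\leq\eps,\qquad\sup_{|h|\leq1}\norm{\delta_hu}_{Z(\Omega_n(c_0))}\leq C_*\qquad(n\in\Z).
\end{equation}
By \eqref{eq Conv} and \eqref{eq Crude}, after increasing $c_0$ we also have
\begin{equation}\label{eq SmallLP}
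\norm{\partial_x^au_{\leq\lambda}}_{Y(\Omega_n(c_0))}\leq C\eps\lambda^a\qquad(n\in\Z,\ \lambda\geq1,\ 0\leq a\leq4).
\end{equation}

The second bound in \eqref{eq Small} still allows a logarithmic divergence in time, which we now remove. Choosing the direction of the Duhamel integral according to the direction of propagation is an idea from scattering theory \cite{E}. It was used for NLS in \cite{T1,KTV}.

\begin{thm}[Long time Strichartz estimate]\label{thm LTS}
We have
\[
\sup_{|h|\leq1}\norm{\delta_hu}_{\cZ(c_0+1)}\leq C_* .
\]
\end{thm}
\begin{proof}
By reflection it suffices to sum over $n\geq0$. Let $g=\delta_hu$ and $G=\delta_hF(u)$, so that $g_t+g_{xxx}=G_x$ and $|G|\leq C(|u|+|u^h|)^k|g|$. Since $c_0\tau\geq2$, the first bound in \eqref{eq Small} controls $u^h$ on $\Omega_n(c_0)$. Therefore, for $c\geq c_0$,
\begin{equation}\label{eq G}
\norm{G}_{Z'(\Omega_n(c))}\leq C\eps^k\norm{g}_{Z(\Omega_n(c))},\qquad\norm{G}_{Z'(Q_n)}\leq C_*(1+\tau_n).
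\end{equation}
The second bound comes from \eqref{eq Zbounds} and \eqref{eq Crude} on unit time intervals. For $0<\nu\leq\frac1{28}$ define
\[
\Lambda(c)=\Big(\sum_{n\geq0}2^{-2\nu n}\norm{g}_{Z(\Omega_n(c))}^2\Big)^{\frac12}.
\]
By \eqref{eq Small}, $\Lambda(c_0)<\infty$, and the term $n=0$ is bounded by $C_*$.

Let $c_0\leq c<c'\leq c_0+1$, and take $m$ as in Lemma \ref{lem Kernel}(2). Note that $\norm{m}_{BV}\leq3$, however small $c'-c$ is. We use Lemma \ref{lem Duhamel} for the fast waves, and Duhamel's formula from time $0$ for the slow waves:
\begin{align*}
m(D)g(t)&=-\lim_{T\to\infty}\int_t^TS(t-t')\partial_xm(D)G\,dt',\\
(1-m(D))g(t)&=S(t)(1-m(D))g(0)+\int_0^tS(t-t')\partial_x(1-m(D))G\,dt'.
\end{align*}
We estimate the right sides on $\Omega_n(c')$, $n\geq1$. The limit holds in the sense of distributions, so bounds that are uniform in $T$ suffice.

The free term contributes at most $C_*$ to $\Lambda(c')$, by \eqref{eq Free} and the bound $\norm{g(0)}_{\dot H^{-1/2}}\lesssim|h|^\sigma\norm{u(0)}_{\Hs}$. Next split $G=G^{\rm in}+G^{\rm out}$ with respect to $c$. By \eqref{eq Off}, Schur's test and \eqref{eq G}, the part $G^{\rm in}$ contributes at most $C\eps^k\Lambda(c)$. By Lemma \ref{lem Kernel}(2) and \eqref{eq Tail}, the part $G^{\rm out}$ contributes at most $C_*(c'-c)^{-20}$. Thus
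\[
\Lambda(c')\leq C\eps^k\Lambda(c)+C_*(c'-c)^{-20},
\]
with constants independent of $c,c',h,\nu$.

Apply this with $c'=c_0+2^{-j}$ and $c=c_0+2^{-j-1}$, for $j=0,\dots,\ell-1$. If $C\eps^k\leq2^{-21}$, we obtain
\[
\Lambda(c_0+1)\leq2^{-21\ell}\Lambda(c_0)+C_*\sum_{j\geq0}2^{-21j}2^{20(j+1)}.
\]
Let $\ell\to\infty$, and then $\nu\to0$.
\end{proof}

We record a consequence. For any $y\in\R$, the difference $\delta_yu$ is a sum of $\lceil|y|\rceil$ translates of a single $\delta_hu$ with $|h|\leq1$, each translated by at most $|y|$. On $\Omega_n(c_0+2)$ we use Theorem \ref{thm LTS} if $\tau_n\geq|y|$, and \eqref{eq Crude} otherwise. This gives $\norm{\delta_yu}_{\cZ(c_0+2)}\leq C_*\langle y\rangle^2$. Both $u_{>\mu}$ and $\partial_x^au_{\leq\mu}$, $a\geq1$, have the form $\int\psi(y)\delta_yu\,dy$ with $\psi$ Schwartz. Hence
\begin{equation}\label{eq Base}
\norm{u_{>\mu}}_{\cZ(c_0+2)}+\sum_{a=1}^4\norm{\partial_x^au_{\leq\mu}}_{\cZ(c_0+2)}\leq C_*(\mu).
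\end{equation}

\subsection{Frequency-localized estimate and additional regularity}
Smoothness of compact solutions to gKdV is known in the setting of \cite{MM,LM}, where the mass is finite and the solution moves to the right, away from all radiation. Neither property is available here. Fix a dyadic $\mu_0\geq c_0+2$.

\begin{thm}\label{thm Reg}
For all $\mu\geq\mu_0$,
\[
\norm{u_{>\mu}}_{\cZ(\mu)}+\norm{u_{>\mu}(0)}_{\dot H^{-1/2}}\leq C_*\mu^{-15/4}.
\]
Consequently $u\in L_t^\infty(\R;\dot H^3)$.
\end{thm}
\begin{proof}
Call the left side $\zeta(\mu)$. By \eqref{eq Base}, $\zeta(\mu_0)+\zeta(2\mu_0)\leq C_*$. Let $\mu\geq4\mu_0$ and $v=u_{\leq\mu/2}$. Then
\[
P_{>\mu}F(u)=m_1(D)G_1+m_2(D)G_2,\qquad G_1=F(u)-F(v),\quad G_2=\mu^{-4}\partial_x^4F(v),
\]
where $m_1=1-\varphi(\xi/\mu)$ and $m_2=(\mu/\xi)^4m_1$. Both symbols have $BV$ norm $O(1)$.

\emph{Step 1: the nonlinear terms.} By \eqref{eq Holder}, \eqref{eq Small} and \eqref{eq SmallLP},
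\[
\norm{G_1}_{\cZ'(\mu/2)}\leq C\eps^k\zeta(\mu/2).
\]
The function $\partial_x^4F(v)$ is a linear combination of terms
\[
F^{(j)}(v)\prod_{i=1}^j\partial_x^{a_i}v,\qquad a_i\geq1,\quad\sum_ia_i=4,
\]
and $|F^{(j)}(v)|\leq C|v|^{k+1-j}$. Write the product as a telescoping sum:
\[
\prod_i\partial_x^{a_i}u_{\leq2\mu_0}+\sum_{4\mu_0\leq\lambda\leq\mu/2}\Big(\prod_i\partial_x^{a_i}u_{\leq\lambda}-\prod_i\partial_x^{a_i}u_{\leq\lambda/2}\Big).
\]
In the first product we estimate one factor by \eqref{eq Base}. Each difference is a sum of products that contain one factor $\partial_x^{a}u_\lambda=\partial_x^aP_\lambda u_{>\lambda/4}$. For this factor, \eqref{eq Conv} and \eqref{eq Crude} give
\[
\norm{\partial_x^au_\lambda}_{\cZ(\mu/2)}\leq\lambda^a\big(C\zeta(\lambda/4)+C_*\mu^{-10}\big).
\]
In both cases the remaining factors have total degree $k$, and we estimate them in $Y$ by \eqref{eq SmallLP}. Altogether,
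\begin{equation}\label{eq Gamma}
\Gamma:=\sum_{i=1,2}\norm{G_i}_{\cZ'(\mu/2)}\leq C\eps^k\sum_{\mu_0\leq\lambda\leq\mu/2}\Big(\frac\lambda\mu\Big)^4\zeta(\lambda)+C_*\mu^{-4}.
\end{equation}
In addition, \eqref{eq Zbounds} and \eqref{eq Crude} on unit time intervals give $\norm{G_i}_{Z'(Q_n)}\leq C_*(1+\tau_n)$, uniformly in $\mu$.

\emph{Step 2: the linear estimate.} We claim that
\begin{equation}\label{eq zeta}
\zeta(\mu)\leq C\Gamma+C_*\mu^{-8}.
\end{equation}
For $t\geq0$, Lemma \ref{lem Duhamel} gives
\begin{equation}\label{eq High}
u_{>\mu}(t)=-\lim_{T\to\infty}\sum_{i=1,2}\int_t^TS(t-t')\partial_xm_i(D)G_i\,dt' .
\end{equation}
Split $G_i$ with respect to $c=\mu/2$. On the sets $\Omega_n(\mu)$, $n\geq1$, we estimate the contribution of $G_i^{\rm in}$ by \eqref{eq Off}, and that of $G_i^{\rm out}$ by Lemma \ref{lem Kernel}(1) and \eqref{eq Tail}. The square sum over $n\geq1$ is then bounded by the right side of \eqref{eq zeta}.

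Next apply $|D|^{-1/2}$ to \eqref{eq High} at $t=0$, and take the norm in $L^2(\{x\leq0\})$. Estimate $G_i^{\rm in}$ by \eqref{eq Free}. For $G_i^{\rm out}$, use \eqref{eq Tail} and Lemma \ref{lem Kernel}(1) with $t=0$ and $b=\xi|\xi|^{-1/2}m_i$. This gives the same bound.

The reflected argument, which integrates toward $t'=-\infty$, handles the sets $\Omega_n(\mu)$ with $n\leq-1$ and the half-line $\{x\geq0\}$. In particular $\norm{u_{>\mu}(0)}_{\dot H^{-1/2}}$ obeys the bound in \eqref{eq zeta}. Finally, Duhamel's formula from time $0$ and Lemma \ref{lem Orth} give $\norm{u_{>\mu}}_{Z(Q_0)}\leq C\norm{u_{>\mu}(0)}_{\dot H^{-1/2}}+C\Gamma$. This proves \eqref{eq zeta}.

\emph{Step 3: induction on the frequency.} Suppose that $\zeta(\lambda)\leq C_3\lambda^{-15/4}$ for $\mu_0\leq\lambda\leq\mu/2$. Then \eqref{eq Gamma} and \eqref{eq zeta} give
\[
\mu^{15/4}\zeta(\mu)\leq C\eps^kC_3\sum_{\lambda\leq\mu/2}(\lambda/\mu)^{1/4}+C_*\leq C_3,
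\]
provided that $\eps$ is small and $C_3$ is large. This proves the first assertion. It implies $\norm{u_\mu(t_*)}_{L^2}\leq C_*\mu^{-13/4}$ for large $\mu$. Since $t_*$ was arbitrary, $u$ is bounded in $\dot H^3$.
\end{proof}

\section{Impossibility of quasi-soliton solutions}\label{sec Quasi}

\subsection{Tao's inequality}
Following \cite{T2}, define the densities and currents
\begin{align*}
\rho&=u^2,&j_M&=3u_x^2+\tfrac{2(k+1)}{k+2}|u|^{k+2},\\
e&=\tfrac12u_x^2+\tfrac1{k+2}|u|^{k+2},&j_E&=\tfrac32u_{xx}^2+2(k+1)|u|^ku_x^2+\tfrac12|u|^{2k+2}.
\end{align*}
All four are nonnegative. Let $J_M(u)=\int j_M\,dx$ and $J_E(u)=\int j_E\,dx$.

Suppose that $u$ is a solution in $L_t^\infty(\Hs\cap\dot H^3)$. Then $u$ is bounded, $u_x\in L_t^\infty H^2$ and $u_t\in L_t^\infty L^2$. This justifies the computation of
\begin{equation}\label{eq Local}
\rho_t+\rho_{xxx}=\partial_xj_M,\qquad e_t+e_{xxx}=\partial_xj_E
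\end{equation}
in the sense of distributions. Moreover $e,j_M,j_E\in L_t^\infty L_x^1$, so the energy is conserved.

The next lemma is due to Tao \cite{T2}. We include a short proof for our range of $k$.

\begin{lem}\label{lem Tao}
For real $f\in H^2(\R)$ and $\beta(f)=\int|f|^{k+2}\,dx$,
\[
M(f)J_E(f)\geq E(f)J_M(f)+\tfrac29\beta(f)^2 .
\]
\end{lem}
\begin{proof}
Let $a=-f_{xx}$ and $b=F(f)$. Then $\langle b,f\rangle=\beta$, and we set $\alpha=\langle a,f\rangle$. Put $\theta=\frac{k+4}{3(k+2)}\leq\frac49$. Since $\langle a,b\rangle=(k+1)\int|f|^kf_x^2\geq0$,
\[
J_E=\tfrac32\norm{a}_2^2+2\langle a,b\rangle+\tfrac12\norm{b}_2^2\geq\tfrac32\norm{a+\theta b}_2^2+\tfrac{1-3\theta^2}2\norm{b}_2^2 .
\]
Pairing $a+\theta b$ and $b$ with $f$, the Cauchy--Schwarz inequality gives $MJ_E\geq\frac32\alpha^2+3\theta\alpha\beta+\frac12\beta^2$. On the other hand, $EJ_M=\frac32\alpha^2+3\theta\alpha\beta+\frac{2(k+1)}{(k+2)^2}\beta^2$. The difference is at least $\frac{k^2}{2(k+2)^2}\beta^2\geq\frac29\beta^2$.
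\end{proof}

\subsection{Interaction Morawetz estimate with infinite mass}
We use a mass--energy interaction functional of the type in \cite{D2}, with a compactly supported weight.

\begin{thm}\label{thm Morawetz}
Let $u\in L_t^\infty(\R;\Hs\cap\dot H^3)$ solve \eqref{gKdV}. For $1\leq R\leq T$,
\[
\int_0^T\Big(\iint_{|x-y|\leq R}\rho(t,y)j_E(t,x)\,dx\,dy-E(u)J_M(u(t))\Big)\,dt\leq C(u)RT^{2s}.
\]
\end{thm}
\begin{proof}
Define $\Psi\in C_c^\infty([-2T,2T])$ by $\Psi'(r)=\varphi(r/R)-\frac RT\varphi(r/T)$. This is possible because the right side has integral zero. Then
\[
|\Psi|\lesssim R,\qquad\one_{|r|\leq R}-\tfrac RT\one_{|r|\leq2T}\leq\Psi'(r)\leq1 .
\]
By H\"older's inequality and $\Hs\subset L^{k/2}$,
\begin{equation}\label{eq LocalMass}
\sup_{t,x}\int_{|y-x|\leq2T}\rho(t,y)\,dy\lesssim_uT^{1-\frac4k}=T^{2s}.
\end{equation}
Hence $\mathcal M(t)=\iint\Psi(y-x)\rho(t,y)e(t,x)\,dx\,dy$ satisfies $|\mathcal M|\lesssim_uRT^{2s}$. When we differentiate using \eqref{eq Local}, the two terms containing $\Psi'''$ cancel, and
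\[
\mathcal M'(t)=\iint\Psi'(y-x)\big(\rho(y)j_E(x)-j_M(y)e(x)\big)\,dx\,dy .
\]
The bounds on $\Psi'$ and \eqref{eq LocalMass} give
\[
\mathcal M'(t)\geq\iint_{|x-y|\leq R}\rho(y)j_E(x)\,dx\,dy-EJ_M-C(u)RT^{2s-1}.
\]
Integrate over $[0,T]$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{thm}\label{thm Quasi}
There is no quasi-soliton solution.
\end{thm}
\begin{proof}
Suppose that $u$ is one. By Theorem \ref{thm Reg} it is bounded in $\dot H^3$, so its energy is finite, positive and conserved.

We first show that $N(t)\sim1$. If $N(t_n)\to0$, then $\norm{u_{>\mu}(t_n)}_{\Hs}\to0$ for each $\mu>0$. Interpolating with the $\dot H^3$ bound, we get $\limsup_n\norm{u_x(t_n)}_{L^2}\lesssim\mu^{1-s}$ for every $\mu$. Hence $\norm{u_x(t_n)}_{L^2}\to0$. Since $\beta(f)\lesssim\norm{f}_{\Hs}^k\norm{f_x}_{L^2}^2$, we obtain $E(u)=0$, which is false.

By interpolation, the functions $u(t,x(t)+\cdot)$ therefore lie in a compact subset of $(\Hs\cap\dot H^2)\setminus\{0\}$. The functionals $E,J_M,J_E,\beta$ are continuous and positive on this set. So they are bounded above and below along the solution. Say $\beta(u(t))\geq\beta_0>0$.

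Let $f(t)=\varphi\big(4(\cdot-x(t))/R\big)u(t)$. It lies in $H^2$ and is supported in $B_t=\{|x-x(t)|\leq R/2\}$. Below, $o(1)$ refers to $R\to\infty$, uniformly in $t$. By compactness, $f-u=o(1)$ in $\dot H^1\cap\dot H^2\cap L^{k+2}\cap L^\infty$. (The terms in which a derivative of the cutoff multiplies $u$ itself are $O(R^{s-1})$ in $L^2$, by \eqref{eq LocalMass}.) So the values of $E,J_M,J_E,\beta$ at $f(t)$ and at $u(t)$ differ by $o(1)$, and
\[
\int_{B_t}j_E(t,x)\,dx=(1+o(1))J_E(f(t)).
\]
Also $\int_{B_t}\rho\geq M(f(t))$. Lemma \ref{lem Tao} now yields
\begin{align*}
\iint_{|x-y|\leq R}\rho(t,y)j_E(t,x)\,dx\,dy&\geq(1+o(1))M(f)J_E(f)\\
&\geq(1+o(1))\big(E(f)J_M(f)+\tfrac29\beta(f)^2\big)\\
&\geq E(u)J_M(u(t))+\tfrac29\beta_0^2+o(1).
\end{align*}
No upper bound on $M(f)$ is used here. Fix $R$ so that the last error is at most $\beta_0^2/9$ in absolute value. Theorem \ref{thm Morawetz} then gives
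\[
\tfrac19\beta_0^2\,T\leq C(u)RT^{2s}\qquad\text{for all }T\geq R .
\]
Since $2s<1$, this fails for large $T$.
\end{proof}

Theorems \ref{thm Two}, \ref{thm Finite} and \ref{thm Quasi} show that $A_c=\infty$. A solution as in Theorem \ref{thm Main} therefore satisfies $\norm{u}_{Y(I)}\leq L(A)<\infty$. By Theorem \ref{thm LWP} it is global and scatters in both directions. This completes the proof of Theorem \ref{thm Main}.

\end{document}
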